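\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathbb{X}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Capa}{Cap}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\title{Packing dimension of harmonic measure and a law of the iterated logarithm for arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the lower half of Makarov's law of the iterated logarithm holds in every plane domain, once the harmonic measure of a disc is replaced by the mean of the Green function on its boundary. It follows that every plane harmonic measure is the sum of a measure of packing dimension at most one and a measure of Hausdorff dimension zero. This strengthens the theorem of Jones and Wolff, and we find all possible pairs of lower and upper local dimensions. In $\R^n$, $n\ge3$, we prove a sharp inequality between these two dimensions in terms of Bourgain's constant. Under the capacity density condition, the extremal packing and Hausdorff dimensions coincide. The examples showing sharpness are non-autonomous Cantor sets.
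\end{abstract}

\section{Introduction and statement of results}

To bound the Hausdorff dimension of a measure from above, one needs a sequence of good scales at a typical point. To bound its packing dimension, one has to control all small scales. This article establishes such a control for the harmonic measure of an arbitrary domain.

Let $\Omega\subset\R^n$ be a domain with non-polar complement and let $\omega$ be its harmonic measure. We write $HD(\omega)$ and $PD(\omega)$ for the least Hausdorff and packing dimensions of a set of full measure, and $d_n$ for the supremum of $HD(\omega)$ over all domains. Makarov \cite{Ma1} showed that $HD(\omega)=1$ for simply connected plane domains, and refined this into a law of the iterated logarithm. Jones and Wolff \cite{JW} proved that $d_2=1$; see also \cite{Wo1}. For $n\ge3$ one has $n-1<d_n<n$ by the works of Bourgain \cite{Bo} and Wolff \cite{Wo2}. The number $n-d_n$ is Bourgain's constant. Its value is unknown, but Colbrook and Sadeghi \cite{CS} and Badger and Jain \cite{BJ} recently proved that $d_n<n-1+e^{-2}$.

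Much less is known about packing dimension. It equals $1$ for simply connected plane domains (Housworth \cite{Ho}). Batakis and Havard \cite{BH} studied non-autonomous conformal Cantor sets with bounded contraction. They expressed $HD(\omega)$ and $PD(\omega)$ as the lower and upper limits of a ratio of entropy and Lyapunov exponent, and proved that both depend continuously on the system. Albert, Badger and Genschaw \cite[\S2]{ABG} asked whether the theorems of Jones--Wolff and Bourgain hold for packing dimension, and whether the extremal value is again $d_n$. Guill\'en-Mola \cite{GM} answered in the negative: for each $n\ge2$ there is a domain with $PD(\omega)=n$.

We show that the two theorems do hold at all small scales when they are stated for the Green function. We then determine how far they can fail for the measure itself.

Let us fix some notation. The local dimensions of $\omega$ are
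$$\alpha(x)=\liminf_{r\to0}\frac{\log\omega(B(x,r))}{\log r},\qquad \beta(x)=\limsup_{r\to0}\frac{\log\omega(B(x,r))}{\log r}.$$
Their essential suprema are $HD(\omega)$ and $PD(\omega)$. We set
$$N(x,r)=\int_0^r\frac{\omega(B(x,s))}{s^{n-1}}\,ds,\qquad \varphi(r)=\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}.$$
For $\omega$-almost every $x$ and small $r$, the number $N(x,r)$ is the mean of the Green function on $\partial B(x,r)$. Our main result is the following.

\begin{Th}\label{LIL}
There is an absolute constant $C$ such that, for every plane domain with non-polar complement, for $\omega$-almost every $x$ and all sufficiently small $r$,
$$N(x,r)\ge r\,e^{-C\varphi(r)}\qquad\text{and}\qquad \omega(B(x,r))\,N(x,r)\ge r^2e^{-C\varphi(r)}.$$
\end{Th}

For simply connected domains this is the lower half of Makarov's law. The function $\varphi$ cannot be replaced by $o(\varphi)$, as the Julia sets of $z^2+c$ with $c\neq0$ small show \cite{PUZ}. The upper half of the law is false for general domains, since the dimension may be less than $1$.

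\begin{Th}\label{plane}
For every plane domain with non-polar complement, the following hold at $\omega$-almost every point $x$.
\begin{enumerate}
\item If $\alpha(x)>0$, then $\omega(B(x,r))\ge re^{-C\varphi(r)}$ for all small $r$, with $C$ absolute. In particular $\beta(x)\le1$.
\item If $p>1$ and $\omega(B(x,r))=O(|\log r|^{-p})$ as $r\to0$, then $\beta(x)\le 2p/(2p-1)$.
\end{enumerate}
Conversely, every pair in
$$\{(\alpha,\beta):0\le\alpha\le\beta\le1\}\ \cup\ \{(0,\beta):1<\beta\le2\}$$
is the almost sure value of $(\alpha(x),\beta(x))$ for the complement of a non-autonomous conformal Cantor set. The bound in (2) is attained for every $p>1$.
\end{Th}

Thus every plane harmonic measure is carried by the union of a set of packing dimension at most $1$ and a set of Hausdorff dimension $0$. This contains the theorem of Jones and Wolff, which is not used in the proof. In higher dimensions the dichotomy becomes a continuous trade-off.

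\begin{Th}\label{space}
Let $n\ge3$ and let $\Omega\subset\R^n$ have non-polar complement. At $\omega$-almost every $x$,
\begin{equation}\label{green-n}
\limsup_{r\to0}\frac{\log N(x,r)}{\log r}\le d_n-n+2
\end{equation}
and
\begin{equation}\label{trade}
\frac n{\beta(x)}-1\ \ge\ \frac{n-d_n}{d_n-n+2}\left(1-\frac{n-2}{\alpha(x)}\right).
\end{equation}
This is sharp. If $n-2<\alpha_0<d_n$, if $(\alpha_0,\beta_0)$ gives equality in \eqref{trade} and if $\varepsilon>0$, there is a non-autonomous Cantor set for which $\alpha(x)\ge\alpha_0-\varepsilon$ and $\beta(x)\ge\beta_0-\varepsilon$ almost everywhere.
\end{Th}

So the upper dimension can be $n$ only where the lower dimension takes its least possible value $n-2$. For instance in $\R^3$, the bound $d_3<102/49$ of \cite{CS} gives $\beta(x)<2.11$ almost everywhere on $\{\alpha\ge2\}$.

Recall that $\Omega$ satisfies the capacity density condition if $\Capa(\bar B(x,r)\setminus\Omega;B(x,2r))\ge cr^{n-2}$ for all $x\in\partial\Omega$ and all small $r$. In the plane this means that the complement is uniformly perfect, as the limit sets of \cite{BH} are when each generation has at least two maps. In this class the questions of \cite{ABG} have a positive answer.

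\begin{Cor}\label{CDC}
For every $n\ge2$, the supremum of $PD(\omega)$ over domains of $\R^n$ satisfying the capacity density condition is $d_n$.
\end{Cor}

Section \ref{tools} collects general tools. Section \ref{discs} is the core of the proof of Theorem \ref{LIL}. There we bound the sums $\sum\omega(D_j)^{1-b}r_j^{\,b+Cb^2}$ over finite unions of discs. Such sums are familiar from multifractal analysis \cite{Ma2}, but we need a bound for discs of unequal radii that is uniform as $b\to0$. We show that a maximizing configuration has no long empty annulus, and we then build a superharmonic function from its hyperbolic metric.

Section \ref{green} contains the lower bounds for the Green function. In the plane we use a variant of the disc replacement of Jones and Wolff. In space we combine a compactness argument, close to one in \cite[\S4]{BJ}, with the idea of Pliss's lemma \cite{Pl}. Section \ref{dims} completes the proofs and gives the examples. The sharpness statements for $n\ge3$ use an approximation theorem from \cite{CS}.

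\section{Subharmonic functions and measures of balls}\label{tools}

The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{The Green function}

For a subharmonic function $u$, let $\mu_u=\Delta u/|S^{n-1}|$ and let $m_u(x,r)$ be the mean of $u$ on $\partial B(x,r)$. Jensen's formula reads
\begin{equation}\label{jensen}
m_u(x,r)=u(x)+\int_0^r\mu_u(B(x,s))\,s^{1-n}\,ds .
\end{equation}
If $u\ge0$, then $\sup_{B(x,r)}u\le Cm_u(x,2r)$.

Let $G$ be the Green function of $\Omega$, extended by zero, regularized, and normalized so that $\mu_G=\omega$ away from the pole. It vanishes off $\Omega$ except on a polar set. Hence $G(x)=0$ for $\omega$-almost every $x$, and then $m_G(x,r)=N(x,r)$ for small $r$. We shall use the standard estimate
\begin{equation}\label{capest}
N(x,2r)\,\Capa(\bar B(x,r)\setminus\Omega;B(x,2r))\le C\,\omega(B(x,2r)).
\end{equation}
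To see it, write $G$ in $B(x,2r)$ as its Poisson integral minus the Green potential of $\omega$. Then integrate against the capacitary measure of $\bar B(x,r)\setminus\Omega$ and apply Harnack's inequality to the Poisson integral.

The next lemma is known as Grishin's lemma.

\begin{Lemma}\label{compare}
If $0\le u\le v$ are subharmonic, then $\mu_u\le\mu_v$ on the set $\{v=0\}$.
\end{Lemma}

\begin{proof}
At $\mu_u$-almost every $x$, the ratio $\mu_v(B(x,r))/\mu_u(B(x,r))$ tends to the density $f(x)$ of the absolutely continuous part of $\mu_v$ with respect to $\mu_u$. If also $v(x)=0$, then $m_v(x,r)/m_u(x,r)\to f(x)$ by \eqref{jensen}. So $f(x)\ge1$.
\end{proof}

We also recall Harnack's principle in long annuli, as used in \cite{Ca}.

\begin{Lemma}\label{annulus}
Let $u>0$ be harmonic in $\{e^{-T}<|z|<e^T\}\subset\C$, with $T\ge1$, and let $a$ be its mean on the unit circle. On this circle $u=a(1+O(e^{-T}))$ and $|\nabla u|\le a(1/T+O(e^{-T}))$.
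\end{Lemma}

\begin{proof}
The mean on $|z|=e^y$ is a positive affine function of $y\in(-T,T)$. So its slope is at most $a/T$ and it is at most $2a$. All Fourier coefficients on all circles are therefore at most $2a$. Hence the $k$-th mode and its gradient are $O(a|k|e^{-|k|T})$ on the unit circle.
\end{proof}

\subsection{Weak doubling}

\begin{Lemma}\label{doubling}
For $\omega$-almost every $x$, all small $r$ and all $R\ge r$,
$$\omega(B(x,R))\le|\log r|^4\,(R/r)^n\,\omega(B(x,r)).$$
In particular $\beta(x)\le n$.
\end{Lemma}

\begin{proof}
A ball $B(y,R)$ is covered by $C(R/r)^n$ cubes of diameter less than $r$. Each of them contributes at most $1$ to $\int\omega(B(x,r))^{-1}d\omega(x)$. By Fubini's theorem,
$$\int\frac{\omega(B(x,R))}{\omega(B(x,r))}\,d\omega(x)\le C(R/r)^n .$$
So the set where $\omega(B(x,2^{-j}))>k^32^{n(k-j)}\omega(B(x,2^{-k}))$ for some $0\le j\le k$ has measure at most $Ck^{-2}$. The Borel--Cantelli lemma concludes the proof.
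\end{proof}

\begin{Lemma}\label{sr}
For $\omega$-almost every $x$ and all small $r$, define $s>r$ by $N(x,s)=2N(x,r)$. Then $s\to0$ as $r\to0$, and
$$N(x,r)\le|\log r|^4\,r^{-n}s^2\,\omega(B(x,r)).$$
\end{Lemma}

\begin{proof}
The function $N(x,\cdot)$ is continuous, strictly increasing and tends to $0$ at $0$. Write $N(x,r)=\int_r^s\omega(B(x,\rho))\rho^{1-n}d\rho$ and use Lemma \ref{doubling}.
\end{proof}

\section{Finite unions of discs}\label{discs}

Fix $\kappa\in(0,1/4]$. A \emph{configuration} is a finite non-empty family of dyadic squares $Q_j\subset[0,1]^2$ with disjoint interiors. Let $D_j$ be the closed disc concentric with $Q_j$ whose radius $r_j$ is $\kappa$ times the side of $Q_j$. Let $E=\bigcup D_j$, and let $\omega_j$ be the harmonic measure of $D_j$ in $\hat\C\setminus E$ seen from $\infty$. For a compact set $K$ we write $G_K$ for the Green function of its complement with pole at $\infty$.

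\begin{Prop}\label{moment}
There are absolute constants $C_1$, $C_2$ and a number $b_0=b_0(\kappa)>0$ such that, for $0<b\le b_0$ and $t=b+C_1b^2$, every configuration satisfies
$$\Phi:=\sum_j\omega_j^{1-b}\,r_j^{\,t}\le C_2 .$$
\end{Prop}

There are finitely many configurations whose squares have side at least $2^{-m}$. It is enough to treat one that maximizes $\Phi$ among them, and we fix such a maximizer for the rest of the section. We take $b_0$ so small that $t\le2b$, and we put
$$L=4\log(1/b).$$

\subsection{Controlling the gaps}

\begin{Lemma}\label{nogap}
If $a\in E$ and $E$ has points in $\{|z-a|\ge e^LR\}$, then $E$ meets the annulus $\{R<|z-a|<e^LR\}$.
\end{Lemma}

\begin{proof}
Suppose not. Let $K$ be the union of the discs inside the annulus and $F$ the union of those outside. We compare $E$ with two competitors: the set $F$, and a set $E'=F\cup K'$ in which $K$ has been enlarged. Let $e^s$ be a large absolute power of $2$, to be chosen at the end. We take $b_0$ small in terms of $s$ and $\kappa$. All implicit constants below are absolute.

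\smallskip
\emph{The second competitor.} Let $S$ be the dyadic square containing $a$ with side in $[\frac12e^{L/2}R,e^{L/2}R)$. It lies in $[0,1]^2$. It contains a square of $K$, so it is not contained in a square of $F$. It contains no square of $F$, because $\dist(a,F)\ge e^LR$. So its interior meets no square of $F$.

The union of the squares of $K$ has diameter $O(R/\kappa)$. Dilate it by $e^s$, and translate it into $S$ by a vector whose coordinates are multiples of the largest side. We obtain dyadic squares, whose discs form a copy $K'$ of $K$ with ratio $e^s$. Thus $E'$ is admissible. Both $K$ and $K'$ lie in $U=B(a,2e^{L/2}R)$. Primes will refer to $E'$.

\smallskip
\emph{Total masses.} Let $\omega^F_z$ be harmonic measure for $\hat\C\setminus F$. The Green function of this domain is $g(z,\xi)=-\log|z-\xi|+h(z,\xi)$, where
$$h(z,\xi)=\int\log|\zeta-\xi|\,d\omega^F_z(\zeta)+G_F(z).$$
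Differentiating in $\xi$ and using the symmetry of $h$, we get $h=h_0+O(b)$ on $U\times U$. Here $h_0=h(a,a)\ge\log(e^LR)$. By Harnack's inequality, $G_F$ and the functions $z\mapsto\omega_z^F(D_j)$ are constant on $U$ up to a factor $1+O(b)$.

Let $\mu$ be the restriction to $K$ of the harmonic measure of $E$, and let $w$ be its mass. On $K$ we have $G_F=\int g(\cdot,\xi)\,d\mu(\xi)$. Integrating against the equilibrium measure of $K$ gives
$$w=\frac{G_F(a)}{\Lambda}(1+O(b)),\qquad\text{where }\Lambda=h_0-\log\capa K\ge L .$$
The same formula holds for $w'$, with $\Lambda-s$ in place of $\Lambda$. Therefore
$$w'/w=(1+\eta_0)(1+O(b)),\qquad \eta_0=\frac s{\Lambda-s}\le\frac12 .$$

\smallskip
\emph{The inner discs.} The set $K$ is separated from $F$ by a round annulus whose radii have ratio at least $e^{L/2}$. By Lemma \ref{annulus}, $G_E/G_K$ is constant up to a factor $1+O(b)$ on the middle circle of this annulus. By the maximum principle the same holds inside. Comparing normal derivatives, we find that $\mu$ is $w(1+O(b))$ times the equilibrium measure of $K$. The same is true of $K'$. So if $X$ is the contribution of $K$ to $\Phi$, that of $K'$ satisfies
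\begin{equation}\label{gain}
X'\ge(1+\eta_0)^{1-b}e^{ts}(1-Cb)\,X\ge(1+\eta_0+sb-Cb)\,X .
\end{equation}

\smallskip
\emph{The outer discs.} For $D_j\subset F$ we have $\omega_\infty^F(D_j)=\omega_j+\pi_j=\omega_j'+\pi_j'$, where
$$\pi_j=\int\omega_\xi^F(D_j)\,d\mu(\xi)=w\,\omega_a^F(D_j)(1+O(b)),$$
and similarly for $\pi_j'$. Hence $\omega_j'\ge(\omega_j-\eta\pi_j)_+$ with $\eta=\eta_0+Cb\le1$. Since $F$ is admissible and $E$ is a maximizer,
\begin{equation}\label{removal}
\sum_{D_j\subset F}\big((\omega_j+\pi_j)^{1-b}-\omega_j^{1-b}\big)\,r_j^t\le X .
\end{equation}
We claim that for all $x\ge0$
\begin{equation}\label{elem}
\frac{x^{1-b}-(x-\eta)_+^{1-b}}{(x+1)^{1-b}-x^{1-b}}\le\eta+Cb .
\end{equation}
The ratio increases on $[0,\eta]$. For $x\ge\eta$ it equals $\int_0^\eta(1-y/x)^{-b}dy\big/\int_0^1(1+y/x)^{-b}dy$, which decreases. At $x=\eta$ it is at most $2^b\eta^{1-b}/(1-b)$, and $\eta^{1-b}\le\eta+b$. This proves \eqref{elem}.

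Apply \eqref{elem} with $x=\omega_j/\pi_j$ and use \eqref{removal}. In passing from $E$ to $E'$, the contribution of $F$ to $\Phi$ decreases by at most $(\eta_0+Cb)X$. Together with \eqref{gain} this gives $\Phi'-\Phi\ge(s-C)bX$, with $C$ absolute. For $s>C$ this contradicts maximality.
\end{proof}

\subsection{Controlling the hyperbolic metric}

The dyadic structure is no longer needed. We apply a similarity so that $0\in E$ and $E$ has diameter $1$. This multiplies $\Phi$ by a factor at least $1/2$. Let $\Omega_0=B(0,3)\setminus E$ and $\delta(z)=\dist(z,\partial\Omega_0)$. Let $\lambda$ be the hyperbolic density of $\Omega_0$, so that $\Delta\log\lambda=\lambda^2$. Put $G=G_E$ and $v=\log G$. Then
\begin{equation}\label{basic}
|\nabla v|\le\lambda\le2/\delta,\qquad|\nabla\log\lambda|\le4/\delta .
\end{equation}
The first two inequalities are those of Harnack and Schwarz. For the last one, let $f$ be an inverse branch on $B(z,\delta(z))$ of a universal covering $\D\to\Omega_0$, with $f(z)=0$. Then $|\nabla\log\lambda(z)|=|f''(z)/f'(z)|$, and Bieberbach's inequality applies.

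\begin{Lemma}\label{hyp}
There is an absolute constant $C_3$ such that, in $\Omega_0$,
$$\delta^{-2}\le C_3\lambda^2+C_3L^8\big(\lambda^2-|\nabla v|^2\big).$$
\end{Lemma}

\begin{proof}
Let $z\in\Omega_0$ and let $a$ be a nearest boundary point. For any other point $a'\in\C\setminus\Omega_0$, comparison with $\C\setminus\{a,a'\}$ gives
\begin{equation}\label{BP}
\lambda(z)\delta(z)\ge\frac{c}{1+\big|\log(\delta(z)/|a'-a|)\big|},
\end{equation}
as in \cite{BP}. By Lemma \ref{nogap}, a round annulus contained in $\Omega_0$ and centred on $\partial\Omega_0$ has ratio of radii at most $e^L$. So $\lambda\delta\ge c/L$ everywhere. A closed curve which is not contractible in $\Omega_0$ satisfies $\int|dz|/\delta\ge\log2$. Its hyperbolic length is therefore at least $c/L$.

Let $T$ be a large absolute constant. The lemma is clear at points where $\lambda\delta$ exceeds a given absolute constant. By \eqref{BP} we may thus assume that $\Omega_0$ contains the annulus centred at $a$ with radii $e^{\pm T}\delta(z)$. Its middle circle passes through $z$, is not contractible, and has hyperbolic length at most $\pi^2/T\le1$.

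The corresponding deck transformation $\gamma$ of $\D$ is hyperbolic, with translation length $\ell\in[c/L,\pi^2/T]$. It moves a lift $\zeta$ of $z$ by a distance $\Delta\le1$. Let $\zeta_0$ be the point of the axis of $\gamma$ nearest to $\zeta$, and let $D$ be its distance to $\zeta$. From $\sinh(\Delta/2)=\sinh(\ell/2)\cosh D$ we get $e^D\le CL$.

Lift $G$ and $\theta:=|\nabla v|/\lambda$ to $\D$. The function $G$ is positive and harmonic on $\D/\langle\gamma\rangle$. This is the annulus $\{e^{-T'}<|z|<e^{T'}\}$ with $T'=\pi^2/\ell\ge T$. Its hyperbolic density on the unit circle is $\pi/(2T')$. Lemma \ref{annulus} gives
$$\theta(\zeta_0)\le2/\pi+O(T'e^{-T'})\le3/4$$
if $T$ is large.

We transport this to $\zeta$ by a form of the Schwarz--Pick lemma for derivatives \cite{Be}. Write $G=\int P(\cdot,x)\,d\sigma(x)$, where $P$ is the Poisson kernel and $\sigma\ge0$. Then $\theta$ is the length of the average of the unit vectors $e_x=\frac12(1-|\zeta|^2)\nabla\log P(\zeta,x)$ for the probability measure $P\,d\sigma/G$. Since $|e_x-e_y|^2=|x-y|^2P(\zeta,x)P(\zeta,y)$,
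$$1-\theta(\zeta)^2=\frac1{2G(\zeta)^2}\iint|x-y|^2P(\zeta,x)^2P(\zeta,y)^2\,d\sigma(x)\,d\sigma(y).$$
The same identity holds at $\zeta_0$, and both $P$ and $G$ change by a factor at most $e^D$ between the two points. Hence $1-\theta(\zeta)^2\ge e^{-6D}(1-\theta(\zeta_0)^2)\ge cL^{-6}$. Finally $\lambda^2-|\nabla v|^2\ge cL^{-6}\lambda^2\ge cL^{-8}\delta^{-2}$.
\end{proof}

\subsection{A superharmonic function}

\begin{proof}[Proof of Proposition \ref{moment}]
Let $\Psi=G^{-b}\lambda^{-t}$. By \eqref{basic}, $|\nabla\log\Psi|\le10b/\delta$. Since $\Delta v=-|\nabla v|^2$,
$$\frac{\Delta\Psi}\Psi=\Delta\log\Psi+|\nabla\log\Psi|^2\le-b\big(\lambda^2-|\nabla v|^2\big)-(t-b)\lambda^2+\frac{100b^2}{\delta^2}.$$
Take $C_1=200C_3$, and take $b_0$ so small that $100C_3bL^8\le1$. Lemma \ref{hyp} gives
$$-\Delta\Psi\ge\tfrac12(t-b)\lambda^2\Psi .$$
Apply Green's formula to $\Psi$ and $G-\varepsilon$ on $\{|z|<2,\ G>\varepsilon\}$. The boundary term on $\{G=\varepsilon\}$ is $-\int\Psi|\nabla G|\,ds\le0$. Letting $\varepsilon\to0$ we get
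\begin{equation}\label{greenid}
\frac{t-b}2\int_{B(0,2)\setminus E}G^{1-b}\lambda^{2-t}\,dA\le\int_{|z|=2}\big(\Psi|\nabla G|+G|\nabla\Psi|\big)\,ds .
\end{equation}

On $|z|=2$ we have $\delta=1$, $\lambda\ge2/3$, $G\ge\log2$ and $|\nabla G|\le1$. So $\Psi\le C$ and $|\nabla\Psi|\le Cb$ there. By Lemma \ref{nogap}, each disc $B(a,r)$ with $a\in E$ and $r\le1/2$ contains a point of $E$ at distance at least $e^{-L}r$ from $a$. Iterating, we find in $E$ a binary Cantor set whose pieces of generation $k$ are $e^{-CLk}$-separated. Its natural measure has energy at most $CL$ (cf.\ \cite{Po}). Thus $G\le\log3-\log\capa E\le CL$ on $|z|=2$. The right side of \eqref{greenid} is then at most $C(1+bL)\le C$.

It remains to bound the left side from below. Let $y=\dist(z,D_j)$ and consider the collars $\{0<y<r_j/2\}$. They are disjoint and lie in $B(0,2)$. The function $G$ is positive and harmonic in $\{0<y<r_j\}$, and its mean on the circle $\{y=r_j/2\}$ is $\omega_j\log(3/2)$. Harnack's inequality and the maximum principle give $G\ge c\,\omega_jy/r_j$ in the collar. Comparison with $\C\setminus D_j$ gives $\lambda\ge c/y$ there. The integral over the collar is therefore at least
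$$c\Big(\frac{\omega_j}{r_j}\Big)^{1-b}r_j\int_0^{r_j/2}y^{t-b-1}\,dy\ \ge\ \frac{c}{t-b}\,\omega_j^{1-b}r_j^t .$$
Summing over $j$ in \eqref{greenid} gives $\Phi\le C_2$.
\end{proof}

\section{Lower bounds for the Green function}\label{green}

\subsection{Controlling the Green function in the plane}

\begin{Prop}\label{LILN}
There is an absolute constant $C$ such that, in any plane domain with non-polar complement, $N(x,r)\ge re^{-C\varphi(r)}$ for $\omega$-almost every $x$ and all small $r$.
\end{Prop}

M\"obius maps preserve harmonic measure and are locally bi-Lipschitz. We may therefore assume that the pole is $\infty$ and that the complement of $\Omega$ lies in $B(\frac{1+i}2,\frac14)$. Put $A=10^5$.

\begin{Def}
A disc $B(x,R)$ is \emph{good} if $x\in\operatorname{supp}\omega$, $G(x)=0$, $R\le1/4$ and
$$N(x,8R)\le A\,\omega(B(x,R/2)).$$
\end{Def}

A good disc satisfies $\omega(B(x,5R))\le C\omega(B(x,R/2))$.

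\begin{Lemma}\label{replace}
There are absolute constants $b_1>0$ and $C$ with the following property. Let $B_j=B(x_j,R_j)$ be finitely many disjoint good discs and let $a_j=\omega(B(x_j,R_j/2))$. Then for $0<b\le b_1$,
$$\sum_ja_j^{1-b}R_j^{\,b+C_1b^2}\le C .$$
\end{Lemma}

\begin{proof}
Let $Q_j\subset B(x_j,R_j/2)$ be a dyadic square containing $x_j$, with side in $(R_j/8,R_j/4]$ and centre $z_j$. These squares form a configuration. Let $D_j$ be its discs, $G'$ its Green function and $\omega_j$ its harmonic measures. By Proposition \ref{moment} it suffices to show that $\omega_j\ge ca_j$ for some absolute choice of $\kappa$.

Let $g_j$ be the Green function of $B_j$ and let $H_j$ be the Poisson integral of $G$ in $B_j$. Then $G=H_j-\int_{B_j}g_j(\cdot,\xi)\,d\omega(\xi)$ in $B_j$. If $|z-x_j|\ge3R_j/4$ and $|\xi-x_j|<R_j/2$, Harnack's inequality gives $g_j(z,\xi)\ge g_j(z,z_j)/25$. Hence
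$$u_j=H_j-\frac{a_j}{25}\,g_j(\cdot,z_j)$$
satisfies $G\le u_j\le H_j$ near $\partial B_j$. It follows that the function $u$ equal to $u_j$ in each $B_j$, and to $G$ elsewhere, is subharmonic in $\C$.

On $D_j$ we have $H_j\le3N(x_j,R_j)\le3Aa_j$ and $g_j(\cdot,z_j)\ge\log(2/\kappa)$. Fix $\kappa$ so that $\log(2/\kappa)\ge75A$. Then $u\le0$ on $\bigcup D_j$. As $u=\log|z|+O(1)$ at infinity, the maximum principle gives $u\le G'$. In particular
$$m_{G'}(x_j,R_j)\ge N(x_j,R_j)\ge a_j\log2 .$$
Let $H_j'$ be the Poisson integral of $G'$ in $B_j$. Since $G'(z_j)=0$, the Riesz formula gives $H_j'(z_j)\le\omega_j\log(16/\kappa)$. By Harnack's inequality $m_{G'}(x_j,R_j)\le3H_j'(z_j)$. Thus $\omega_j\ge ca_j$.
\end{proof}

\begin{Lemma}\label{LILgood}
There is an absolute constant $M$ such that, for $\omega$-almost every $x$, every sufficiently small good disc $B(x,R)$ satisfies $\omega(B(x,R/2))\ge Re^{-M\varphi(R)}$.
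\end{Lemma}

\begin{proof}
For large $k$ let $b=(2^{-k}\log k)^{1/2}$ and $\Lambda=(2C_1+2)(2^k\log k)^{1/2}$. Let $S_k$ be the set of centres of good discs with
$$2^k\le|\log R|<2^{k+1}\qquad\text{and}\qquad\omega(B(x,R/2))\le Re^{-\Lambda}.$$
By Vitali's lemma, there are finitely many disjoint such discs whose fivefold dilates cover $S_k$. By Lemma \ref{replace}, the outer measure of $S_k$ is at most
$$C\sum a_j\le Ce^{-b\Lambda}\sum a_j^{1-b}R_j^b\le C\exp\big(-b\Lambda+C_1b^22^{k+1}\big)=Ck^{-2}.$$
Since $\Lambda\le C\varphi(R)$ for these radii, the Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LILN}]
Let $x\in\operatorname{supp}\omega$ satisfy $G(x)=0$ and the conclusions of Lemmas \ref{doubling} and \ref{LILgood}. Put $\psi(r)=re^{-(M+1)\varphi(r)}$ and $f(r)=N(x,r)/\psi(r)$. It suffices to show that $\liminf_{r\to0}f(r)>0$.

Suppose not. Then there are arbitrarily small $r$ with $f(r)\le1$ and $f(r)\le f(2r)$. Indeed, otherwise repeated doubling of $r$ would bound $f$ from below by $1$ or by its minimum on a fixed interval $[r_0,2r_0]$. Fix such an $r$, and put $\rho_i=2\cdot16^ir$ and $w_i=\omega(B(x,\rho_i))$. As $\psi(2r)\ge2\psi(r)$, we have $N(x,2r)\ge2N(x,r)$. Hence
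$$N(x,\rho_0)\le2\big(N(x,2r)-N(x,r)\big)\le2w_0 .$$
Let $i\ge0$ be the first index with $w_{i+1}\le16^3w_i$. By this choice and Lemma \ref{doubling},
$$16^{3i}w_0\le w_i\le|\log r|^4\,16^{2i}w_0 ,$$
so $16^i\le|\log r|^4$. Moreover
$$N(x,\rho_{i+1})\le2w_0+(w_1+\dots+w_{i+1})\log16\le Aw_i .$$
Thus $B(x,2\rho_i)$ is a good disc, and its radius tends to $0$ with $r$. Lemma \ref{LILgood} gives $w_i\ge re^{-M\varphi(r)}$. On the other hand, by Lemma \ref{doubling},
$$w_i\le|\log r|^{12}w_0\le C|\log r|^{16}\omega(B(x,r/2))\le C|\log r|^{16}N(x,r)\le C|\log r|^{16}\psi(r).$$
For small $r$ these two bounds are incompatible.
\end{proof}

\subsection{Controlling the Green function in space}

In this paragraph $n\ge3$, we fix $\gamma>d_n-n+2$, and constants depend on $n$ and $\gamma$.

\begin{Lemma}\label{compact}
For every $\eta>0$ there is $\varrho>0$ with the following property. Let $S\subset\bar B(0,1)$ be non-empty, and let $v$ be subharmonic in $B(0,3)$ with $0\le v\le(\dist(\cdot,S)+\varrho)^\gamma$. Then $\mu_v(\{\dist(\cdot,S)\le\varrho\})\le\eta$.
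\end{Lemma}

\begin{proof}
Otherwise take counterexamples with $\varrho\to0$. Along a subsequence, the closures of the sets converge to a compact set $F$, the functions converge in $L^1_{loc}$ to a subharmonic function $v$, and the Riesz measures converge weakly. We have $0\le v\le\dist(\cdot,F)^\gamma$ and $\mu_v(F)\ge\eta$.

By \eqref{jensen}, $\mu_v(B(x,r))\le Cr^{n-2+\gamma}$ for $x\in F$ and small $r$. Hence $\mu_v|_F$ vanishes on sets of Hausdorff dimension at most $d_n$, and in particular on polar sets.

Let $\Omega'$ be the component of $B(0,3)\setminus F$ containing $\partial B(0,2)$. Let $G'$ and $\omega'$ be its Green function and harmonic measure, with a pole on $\partial B(0,5/2)$. The function $v$ tends to $0$ on $F$, so the maximum principle gives $v\le KG'$ in $B(0,2)$ for some $K$. Since $G'=0$ on $F$ outside a polar set, Lemma \ref{compare} gives $\mu_v|_F\le K\omega'$. But $\omega'$ is carried by a set of dimension at most $d_n$. So $\mu_v(F)=0$, a contradiction.
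\end{proof}

We need the strong law of large numbers for martingales in the following form. If $(\mathcal F_k)$ is a filtration, $q$ is fixed, $Y_k$ is $\mathcal F_{k+q}$-measurable and $\sup_k\mathbb E\,Y_k^2<\infty$, then
\begin{equation}\label{SLN}
\frac1K\sum_{k\le K}\big(Y_k-\mathbb E[Y_k\,|\,\mathcal F_k]\big)\longrightarrow0\quad\text{almost surely.}
\end{equation}
This follows from \cite[Theorem 2.18]{HH} by splitting the sum into residue classes modulo $q$.

We apply it to the normalized measure $\omega$ and to the $2^n$ dyadic grids whose cubes of generation $k$ are
$$2^{-k}\big([0,1)^n+j+(-1)^kg\big),\qquad j\in\mathbb Z^n,$$
where $g\in\{0,1/3\}^n$ is fixed. Let $Q^g_k(x)$ be the cube containing $x$. For every $x$ and $k$ there is a $g$ such that
\begin{equation}\label{third}
B(x,8\cdot2^{-k})\subset Q^g_{k-6}(x).
\end{equation}
Below, $k$ is large enough for such balls centred on $\partial\Omega$ to avoid the pole.

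\begin{Lemma}\label{density}
Let $P_k^m$ be the set of $x\in\partial\Omega$ such that $G(x)=0$ and
$$N(x,2^{-k-j})\le2^{-\gamma j}N(x,2^{-k})\qquad\text{for }1\le j\le m.$$
For every $\eta>0$ there is $m$ such that, for $\omega$-almost every $x$, the set $\{k:x\in P_k^m\}$ has upper density at most $C\eta$.
\end{Lemma}

\begin{proof}
Take $m\ge1$ with $\sqrt n\,2^{-m}\le\varrho$, where $\varrho$ is given by Lemma \ref{compact}. Let $r=2^{-k}$ and let $Q$ be a cube of generation $k-6$ in one of the grids, with $\omega(Q)>0$. Let $S_Q$ be the set of $x\in P_k^m$ with $B(x,8r)\subset Q$.

For $x\in S_Q$, the condition with $j=1$ gives $N(x,r)\le C(N(x,r)-N(x,r/2))$. Hence $N(x,8r)\le Cr^{2-n}\omega(Q)$. The conditions for all $j\le m$ then give
$$G(y)\le Cr^{2-n}\omega(Q)\big(|y-x|/r+2^{-m}\big)^\gamma\qquad\text{for }|y-x|\le4r .$$
Cover $S_Q$ by a bounded number of balls $\bar B(x_0,r)$ with $x_0\in S_Q$. For each of them, apply Lemma \ref{compact} to $G(x_0+r\,\cdot)/(Cr^{2-n}\omega(Q))$. We find that the cubes of generation $k+m$ which meet $S_Q$ have total measure at most $C\eta\,\omega(Q)$.

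Let $A_k^g$ be the union of all these cubes in the grid $g$. Its conditional probability given generation $k-6$ is at most $C\eta$. By \eqref{SLN}, the set $\{k:x\in A_k^g\}$ almost surely has upper density at most $C\eta$. By \eqref{third}, $P_k^m\subset\bigcup_gA_k^g$ up to a null set.
\end{proof}

\begin{Prop}\label{greenspace}
For $\omega$-almost every $x$ we have $N(x,r)\ge r^{\gamma+o(1)}$ as $r\to0$.
\end{Prop}

\begin{proof}
Let $a_k=\log\big(N(x,2^{-k})/N(x,2^{-k-1})\big)$, and let $q$ be an integer with $2^{q}>4\sqrt n$. By the definition of $N$ and \eqref{third},
$$0\le a_k\le C+\log\frac{\omega(B(x,2^{-k}))}{\omega(B(x,2^{-k-2}))}\le C+\max_g\log\frac{\omega(Q^g_{k-6}(x))}{\omega(Q^g_{k+q}(x))}.$$
A cube has boundedly many descendants $q+6$ generations later. So, given generation $k-6$ of the grid $g$, the last logarithm exceeds $y$ with conditional probability at most $Ce^{-y}$. Applying \eqref{SLN} to its square, we get
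$$\limsup_{K\to\infty}\frac1K\sum_{k\le K}a_k^2\le C\quad\text{almost everywhere.}$$

Put $Y_k=\log N(x,2^{-k})+\gamma k\log2$ and fix a large $k_0$. Let $K>k_0$ and $Z_k=\max_{k\le j\le K}Y_j$. If $Z_k>Z_{k+1}$, then $Z_k=Y_k$ and $Z_k-Z_{k+1}\le a_k$. In that case either $x\in P_k^m$ or $k>K-m$. By the Cauchy--Schwarz inequality,
$$Y_{k_0}-Y_K\le Z_{k_0}-Z_K\le\Big(m+\#\{k\le K:x\in P_k^m\}\Big)^{1/2}\Big(\sum_{k\le K}a_k^2\Big)^{1/2}.$$
Lemma \ref{density} gives $\liminf Y_K/K\ge-C\sqrt\eta$ almost everywhere. Let $\eta\to0$ along a sequence.
\end{proof}

\section{Dimensions of harmonic measure}\label{dims}

\subsection{Back to the measure of balls}

We fix a typical point $x$ and write $w=\omega(B(x,r))$ and $N=N(x,r)$. Let $s$ be as in Lemma \ref{sr}.

\begin{proof}[Proof of Theorem \ref{LIL}]
The first inequality is Proposition \ref{LILN}. Applied at the radius $s$, it gives $s\le2Ne^{C\varphi(s)}\le2Ne^{C\varphi(r)}$. Lemma \ref{sr} then gives $N\le4|\log r|^4r^{-2}N^2e^{2C\varphi(r)}w$. This is the second inequality, with a larger absolute constant.
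\end{proof}

\begin{proof}[Proof of (1) and (2) in Theorem \ref{plane}]
If $\alpha(x)>a>0$, then for small $r$
$$N\le\int_0^r\min(w,\rho^a)\frac{d\rho}\rho\le\frac wa\Big(1+\log\frac1w\Big)\le\frac{4w}{a}|\log r| ,$$
where we used $\beta(x)\le2$. So (1) follows from Theorem \ref{LIL}. Under the hypothesis of (2),
$$N\le\int_0^\infty\min(w,Cy^{-p})\,dy\le C'w^{1-1/p},$$
with constants depending on $x$ and $p$. Theorem \ref{LIL} gives $w^{2-1/p}\ge r^{2+o(1)}$.
\end{proof}

\begin{proof}[Proof of \eqref{green-n} and \eqref{trade}]
Inequality \eqref{green-n} follows from Proposition \ref{greenspace}. Since $N$ is finite, $\alpha(x)\ge n-2$. In case of equality, \eqref{trade} reduces to $\beta(x)\le n$. Assume then that $\alpha(x)>a>n-2$. Since $d_n<n$, we may take $d_n-n+2<\gamma<2$. For small $r$ we have $s^\gamma\le2N$, so Lemma \ref{sr} gives
$$w\,N^{2/\gamma-1}\ge r^{n+o(1)} .$$
On the other hand,
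$$N\le\int_0^r\min(w,\rho^a)\rho^{1-n}d\rho\le Cw^{1-(n-2)/a}.$$
Therefore $n/\beta(x)\ge1+(2/\gamma-1)(1-(n-2)/a)$. Let $a\to\alpha(x)$ and $\gamma\to d_n-n+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CDC}]
By \eqref{capest}, the capacity density condition gives $w\ge cr^{n-2}N$. Hence $\beta(x)\le d_n$, by Theorem \ref{LIL} or by \eqref{green-n}. For $n=2$ the disc attains the bound. For $n\ge3$ it is approached by the complements of the non-polar self-similar sets of Theorem \ref{CSth} below, which satisfy the condition by self-similarity.
\end{proof}

\subsection{Non-autonomous Cantor sets in the plane}

We prove the converse part of Theorem \ref{plane}. The sets are limit sets of the kind studied in \cite{BH}, without the lower bound on the contraction rates. For integers $J\ge2$ and $1\le M\le J$, and for $H\ge16$, let
$$q(w)=H\prod_{l=1}^M(1-4^{-l}w),\qquad P(z)=q\big((16z)^J\big).$$
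On each circle $|w-4^l|=4^l/2$ we have $|q|\ge\frac H2\prod_{j\ge1}(1-\frac324^{-j})>4$. By Rouch\'e's theorem, $P$ has $JM$ inverse branches on $B(0,4)$, with disjoint images in $B(0,1/2)$. The zeros of $P$ lie on the $M$ circles $|z|=4^{l/J}/16$, with $J$ equally spaced zeros on each. At those on the $l$-th circle, $|P'|\asymp HJ4^{l(l-1)/2}$.

Take such polynomials $P_k$, with parameters $(J_k,M_k,H_k)$ satisfying $\sum2^{-k}\log H_k<\infty$. Put
$$T_k=P_k\circ\dots\circ P_1,\qquad m_k=1/\deg T_k,\qquad \X=\bigcap_kT_k^{-1}(\bar\D).$$
The leading coefficient of $P_j$ has modulus at most $H_j16^{\deg P_j}$. Hence
$$-\log\capa T_k^{-1}(\bar\D)\le\sum_j(m_j\log H_j+m_{j-1}\log16)<\infty .$$
So $\X$ is non-polar, and its harmonic measure from $\infty$ is the limit of the equilibrium measures of the sets $T_k^{-1}(\bar\D)$. These are the normalized pull-backs of arclength. Thus every cylinder of generation $k$ has measure $m_k$.

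For $x\in\X$, let $\rho_k$ be the modulus of the derivative at $0$ of the branch of $T_k^{-1}$ whose image contains $x$. By Koebe's theorem, $\rho_{k-1}/\rho_k\asymp H_kJ_k4^{l(l-1)/2}$ for some $l\le M_k$. For $\rho_k\le r=y\rho_{k-1}\le\rho_{k-1}$, counting zeros of $P_k$ gives
\begin{equation}\label{count}
\omega(B(x,r))\asymp m_k\,(1+J_ky)\min(M_k,1+J_ky),
\end{equation}
up to a bounded change of the radius.

\smallskip
\emph{The pairs with $\beta\le1$.} Take $M_k=1$ and a set $I$ of positive integers. Let $(J_k,H_k)=(2^k,16)$ for $k\in I$ and $(J_k,H_k)=(2,16\cdot2^k)$ for $k\notin I$. Then
$$|\log\rho_k|=\log2\sum_{j\le k}j+O(k),\qquad|\log m_k|=\log2\sum_{j\le k,\,j\in I}j+O(k).$$
So $\alpha(x)$ and $\beta(x)$ are the lower and upper limits of the ratio of these two sums. A suitable choice of $I$ gives any pair $0\le\alpha\le\beta\le1$.

\smallskip
\emph{The pairs with $\beta>1$.} Let $0<\theta\le1$ and $p=(1+\theta)/(2\theta)$. Take $H_k=16$ and $M_k=\lfloor J_k^\theta\rfloor$. Let $J_k$ grow so fast that $|\log\rho_{k-1}|+|\log m_{k-1}|=o(\log J_k)$ uniformly in $x$. At $y=1/J_k$, formula \eqref{count} gives $\beta(x)\ge1+\theta$.

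Next, $|\log\rho_k|\le CJ_k^{2\theta}$, so $m_k\le C|\log\rho_k|^{-p}$. By \eqref{count}, $\omega(B(x,r))$ is at most $Cm_k$ for $y\le1/J_k$, and at most $Cym_{k-1}$ for $y\ge1/J_k$. In both cases
$$\omega(B(x,r))\le C|\log r|^{-p}.$$
By parts (1) and (2) of the theorem, or by $\beta\le2$ when $\theta=1$, we have almost everywhere $\alpha(x)=0$ and $\beta(x)=2p/(2p-1)=1+\theta$. This completes the proof of Theorem \ref{plane}.\qed

\subsection{Non-autonomous Cantor sets in space}

It remains to prove the sharpness of \eqref{trade}. For a non-polar compact set $Y\subset\R^n$, let $\nu_Y$ be its equilibrium probability measure and $I(Y)$ the Newtonian energy of $\nu_Y$. If the complement of $Y$ is connected, $\nu_Y$ is equivalent to its harmonic measure. The two measures then have the same local dimensions almost everywhere.

\begin{Th}[{Colbrook and Sadeghi \cite[Theorem 1.3]{CS}}]\label{CSth}
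Let $n\ge3$, $A\ge2$ and $\varepsilon>0$. There are finitely many homotheties $S_i$ such that the balls $S_i(\bar B(0,A))$ are disjoint and contained in $B(0,1)$, the attractor $K$ is non-polar, and $\nu_K$ is exact dimensional, of dimension greater than $d_n-\varepsilon$.
\end{Th}

Fix $\tau>0$ and a small $\varepsilon>0$. Take such a system, with $A$ large in terms of $\varepsilon$. Let $R_i$ be the ratio of $S_i$, and put
$$p_i=\nu_K(S_iK),\qquad\chi=-\sum p_i\log R_i\ge1,\qquad h=-\sum p_i\log p_i .$$
Let $\Gamma_J$ be a system of $J^n$ homotheties of ratio $J^{-n/(n-2)}$, which send $0$ to the points of a cubic grid of mesh $\asymp1/J$ in $B(0,1/2)$. This is the critical size familiar from homogenization \cite{CM}. For large $J$ the images of $\bar B(0,A)$ are again disjoint and contained in $B(0,1)$.

Let $\X$ be the limit set of the following non-autonomous system: a stretch of $T_1$ generations of $(S_i)$, one generation of $\Gamma_{J_1}$, a stretch of $T_2$ generations of $(S_i)$, one generation of $\Gamma_{J_2}$, and so on. Here $J_k=\lceil e^{\tau\chi T_k}\rceil$, $T_1$ is large and $T_{k+1}/T_k\to\infty$. Let $\X_j$ be the limit set of the system deprived of its first $j$ generations.

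\smallskip
\emph{Energies.} Let $Y\subset\bar B(0,1)$ be compact and non-polar, and let $K_T(Y)$ be the union of the sets $S_wY$ over words $w$ of length $T$. Consider the measure $\sum_w\nu_K(S_wK)\,(S_w)_*\nu_Y$. By dominated convergence, the part of its energy coming from distinct words tends to $I(K)$ as $T\to\infty$, uniformly in $Y$. The rest is at most $CI(Y)$ times the energy of $\nu_K$ on pairs of points in a common cylinder of generation $T$, which tends to $0$. Distributing mass equally among the copies of $Y$ in $\Gamma_J(Y)$ gives a similar bound. We obtain
$$I(K_T(Y))\le I(K)+o(1)\,(1+I(Y)),\qquad I(\Gamma_J(Y))\le C(1+I(Y)).$$
Apply these bounds by backward induction to the finite approximations of $\X$. For $T_1$ large, they show that $\X$ is non-polar and that $I(\X_j)\le C_K$ whenever $\X_j$ starts with a grid. This has two consequences.
\begin{itemize}
\item[--] If $\X_j$ starts with $\Gamma_J$, the $\nu_{\X_j}$-measure of each of its $J^n$ pieces is at most the capacity of the piece divided by that of $\X_j$. So it is at most $C_KJ^{-n}$.
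\item[--] If $\X_j$ starts with at least $T_*$ generations of $(S_i)$, and $T_*$ is a large constant, then its $i$-th piece has measure $(1+O(\varepsilon))p_i$. Indeed, as this number of generations tends to infinity, any weak limit of $\nu_{\X_j}$ is carried by $K$ and has energy at most $I(K)$. So it is $\nu_K$.
\end{itemize}

\smallskip
\emph{Cylinders.} Rescale a cylinder of generation $j$ to $\X_j$. The rest of $\X$ then lies outside $B(0,A)$. The functions $1-U$, where $U$ is the capacitary potential of $\X$ or of $\X_j$, are positive and harmonic in $\{1<|y|<A\}$. For large $A$ they are constant up to a factor $1+O(\varepsilon)$ on $|y|=\sqrt A$, since positive harmonic functions on $\R^n\setminus\{0\}$ are radial. By the maximum principle and Lemma \ref{compare}, the normalized restriction of $\nu_\X$ to the cylinder is $(1+O(\varepsilon))\nu_{\X_j}$.

Hence, given the past, the letter $i$ has conditional probability $(1+O(\varepsilon))p_i$ at all but the last $T_*$ generations of each stretch. By \eqref{SLN}, at almost every point the logarithms of the size and of the measure of the cylinders decrease along the stretches at average rates $\chi(1+O(\varepsilon))$ and $h+O(\varepsilon\chi)$. The same argument applied to $K$ shows that $h/\chi=d_n+O(\varepsilon)$. In a grid generation, a ball of relative radius $y\in[1/J,1]$ meets $O((Jy)^n)$ pieces, so its relative measure is $O(y^n)$.

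\smallskip
\emph{Conclusion.} At almost every $x$, up to an error $O(\varepsilon|\log r|)$, the quantity $-\log\nu_\X(B(x,r))$ is bounded below by a piecewise linear function of $|\log r|$. For each $k$ in turn, this function has
\begin{itemize}
\item[--] slope $d_n$ on an interval of length $\chi T_k$,
\item[--] slope $n$ on an interval of length $\tau\chi T_k$,
\item[--] slope $0$ on an interval of length $2\tau\chi T_k/(n-2)$.
\end{itemize}
Since $T_{k+1}/T_k\to\infty$, it follows that $\alpha(x)\ge\alpha_0-O(\varepsilon)$ and $\beta(x)\ge\beta_0-O(\varepsilon)$, where
$$\alpha_0=\frac{d_n+n\tau}{1+n\tau/(n-2)},\qquad\beta_0=\frac{d_n+n\tau}{1+\tau}.$$
For this pair, both sides of \eqref{trade} equal $(n-d_n)/(d_n+n\tau)$. As $\tau$ runs over $(0,\infty)$, $\alpha_0$ runs over $(n-2,d_n)$. This completes the proof of Theorem \ref{space}.\qed

\end{document}
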